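\documentclass[11pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand\LL{{\mathcal L}}

\begin{document}

\title{Minimum $k$-way cut in planar graphs is solvable in\\ quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the minimum $k$-way cut problem for planar graphs when $k$ is part of the input. The problem is NP-hard in general graphs, and it has been open whether the same holds in planar graphs. We solve the planar problem exactly, for all $k$, in deterministic quasi-polynomial time. More precisely, the time is $2^{O(\log^{15}(mU))}$ for $m$ edges with integer weights up to $U$. Thus, with polynomially bounded weights, the problem is not NP-hard unless all of NP has quasi-polynomial algorithms.

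We also show that there is no polynomial time algorithm unless FPT $=$ W[1], even for simple unweighted planar graphs of maximum degree five. Under these two standard assumptions, planar $k$-way cut is therefore NP-intermediate.

Finally, for planar graphs with arbitrary weights, we give a different algorithm with running time $k^{O(k)}n^{O(1)}$. Kawarabayashi and Thorup [2011] had proved fixed-parameter tractability in $k$ for simple unweighted planar graphs.
\end{abstract}

\section{Introduction}
A {\em $k$-way cut\/} of a graph is an edge set whose deletion leaves at least $k$ components, and the {\em minimum $k$-way cut problem\/} asks for one of least weight. It is polynomial for each fixed $k$ and NP-hard for unrestricted $k$ \cite{GH94}.

Our subject is planar graphs with unrestricted $k$. If the $k$ components have to separate $k$ given terminals, the planar problem is NP-hard, as shown by Dahlhaus et al.~\cite{DJPSY94}. Without terminals its complexity has remained unknown. Bateni, Farhadi, and Hajiaghayi \cite{BFH19} gave a polynomial time approximation scheme, and pointed out that NP-hardness was open.

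We show that a minimum $k$-way cut of a planar graph with $m$ edges and weights from $\{1,\dots,U\}$ can be found deterministically in $2^{O(\log^{15}(mU))}$ time, whatever the value of $k$ (Theorem~\ref{thm:main}). The best previous bound that we know for unrestricted $k$ is the $2^{\tilde O(\sqrt n)}$ of dynamic programming over planar separators, where $n$ is the number of vertices. We have not tried to optimize the exponent $15$.

Quasi-polynomial time cannot be improved to polynomial time unless FPT $=$ W[1]. This holds already for simple unweighted planar graphs of maximum degree five (Theorem~\ref{thm:hard}). For unweighted graphs, and for polynomially bounded weights, the problem is thus neither NP-hard nor in P, provided that NP has no quasi-polynomial algorithms and FPT $\ne$ W[1].

For exponentially large weights we do not settle NP-hardness. We do prove that the planar problem with arbitrary positive weights is fixed-parameter tractable (FPT) in $k$, with running time $k^{O(k)}n^{O(1)}$ (Theorem~\ref{thm:fpt}). Table~\ref{tab} summarizes the situation.

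\begin{table}[t]
\begin{center}
\begin{tabular}{l|cc}
& unrestricted $k$ & parameterized by $k$\\\hline
general graphs & NP-hard \cite{GH94} & W[1]-hard \cite{DEFPR03}\\
planar, simple unweighted & quasi-polynomial [This paper] & FPT \cite{KT11}\\
planar, polynomial weights & quasi-polynomial [This paper] & FPT [This paper]\\
planar, arbitrary weights & NP-hardness open & FPT [This paper]
\end{tabular}
\caption{Status of minimum $k$-way cut. By Theorem~\ref{thm:hard}, none of the planar problems with unrestricted $k$ is polynomial unless FPT $=$ W[1].}\label{tab}
\end{center}
\end{table}

\subsection{More history}
\paragraph{General graphs.}
The $n^{O(k^2)}$ bound of Goldschmidt and Hochbaum \cite{GH94} was lowered to roughly $n^{2k}$ by Karger and Stein \cite{KS96} and, deterministically, by Thorup \cite{Tho08}. Gupta et al.~\cite{GHLL22} reached roughly $n^k$, and there are recent further improvements by Li and Vaughn \cite{LV26} and Vaughn \cite{Vau26}. Downey et al.~\cite{DEFPR03} proved W[1]-hardness in $k$. Kawarabayashi and Thorup \cite{KT11} showed that the problem is FPT in the number $s$ of cut edges, and Lokshtanov, Saurabh, and Surianarayanan \cite{LSS20} obtained $s^{O(k)}n^{O(1)}$ time for unweighted graphs.

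\paragraph{Planar graphs.}
Work on the planar case goes back to Hochbaum and Shmoys \cite{HS85}, who treated $k=3$. For weighted planar graphs, the algorithms of Dahlhaus et al.~\cite{DJPSY94} and Hartvigsen \cite{Har93} take $n^{\Theta(k)}$ time, as do the general algorithms above. Downey et al.\ asked whether the planar problem is FPT in $k$. Kawarabayashi and Thorup answered this for simple unweighted graphs with a $2^{O(k^2)}n$ algorithm. They use that the optimum has $O(k)$ edges, which fails with weights.

\paragraph{Techniques.}
The problem would be easy if each component had a fixed price and we only had to minimize weight minus revenue \cite{Bar00,RS08}. For most $k$ no price need give $k$ components. We replace the price by a {\em rule}. For each possible trade of weight against components, the rule asserts that the optimum cannot make this trade, or that it cannot make the opposite one. Rules are specified by a polylogarithmic number of bits. They may err, but we can correct them so that only polylogarithmically many errors occur in disjoint places. The proof adapts the counting of shattered sets that Alon, Hanneke, Holzman, and Moran \cite{AHHM21} used for partial concept classes.

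We draw the optimum as a system of disjoint curves, as in the loop model of Baxter, Kelland, and Wu \cite{BKW76}. In a region where the rule is correct, two homotopic candidates for a piece of curve offer opposite trades, so one of them can be discarded. This leaves a short list of candidates. The regions are the faces of a subgraph that we call a {\em frame}. Routing a new frame along listed curves, we halve the number of contacts between the frame and the optimum. This step uses Baker's shifting \cite{Bak94} and the familiar construction of planar separators from tree paths \cite{LT79}. When few contacts remain, we can guess the curves themselves.

The algorithm for arbitrary weights combines Thorup's tree packing \cite{Tho08} with a merging of intervals in the style of Guillemot and Marx \cite{GM14}, and with the dynamic programming over connected sets known from twin-width \cite{BGKTW21}.

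\section{Quasi-polynomial algorithm for planar graphs}
Let $G=(V,E)$ be a plane graph with edges $e_1,\dots,e_m$ and weights $w(e_i)\in\{1,\dots,U\}$. Loops and parallel edges are allowed. We may assume that $G$ is connected, since identifying one vertex from each component only shifts $k$. Put $\ell=\lceil\log_2(2mU)\rceil$.

For $A\subseteq E$, let $\kappa(A)$ be the number of components of $G-A$. This function is {\em supermodular}: if $A\subseteq A'$ and $Z\cap A'=\emptyset$, then
\[\kappa(A\cup Z)-\kappa(A)\le\kappa(A'\cup Z)-\kappa(A').\]
We break ties with the weights $w^*(e_i)=w(e_i)+2^{-i}$. Throughout this section, $C$ is the unique $w^*$-cheapest set with $\kappa(C)\ge k$. The {\em status\/} of an edge is {\em cut\/} if it is in $C$, and {\em uncut\/} otherwise.

When the algorithm {\em guesses\/} something, it tries all possibilities. In the end it returns the cheapest $k$-way cut found on any branch, so for correctness we only consider the branch with the right guesses. It also makes {\em recursive calls}. These are always on planar graphs with at most $m/2$ edges, with the weights and the edge order inherited from $G$.

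\subsection{Moves and rules}
We start by fixing a drawing. Thicken each vertex of $G$ to a disc, and each edge to a rectangle attached along its two short sides. This divides the sphere into {\em cells}: vertex cells, rectangles, and face cells. Their boundaries form a cubic plane graph $\Theta$ whose {\em nodes\/} are the $4m$ corners of the rectangles. We extend $\Theta$ to a triangulation $\Gamma$ by placing a new node in each cell and joining it to the corners of the cell.

Let $R$ be a set of nodes of $\Gamma$. An edge of $G$ is {\em inner\/} for $R$ if all four corners of its rectangle are in $R$, and {\em outer\/} if none is. Let $C^-$ be $C$ without the outer edges, and let $C^+$ be $C$ together with all outer edges. For a nonempty edge set $Z$ whose smallest index is $i$, put $\hat w(Z)=w(Z)+2^{-i}$. Note that $w^*(Z)\le w^*(Z')$ implies $\hat w(Z)\le\hat w(Z')$.

\begin{definition}
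A {\em move in $R$} is a nonempty set $Z$ of inner edges of one of two kinds.
\begin{itemize}
\item $Z\cap C=\emptyset$. The move cuts $Z$. It has gain $\kappa(C^-\cup Z)-\kappa(C^-)$ and cost $\hat w(Z)$.
\item $Z\subseteq C$. The move restores $Z$. It has gain $\kappa(C^+\setminus Z)-\kappa(C^+)$ and cost $-\hat w(Z)$.
\end{itemize}
A {\em type} is a pair $(d,c)$ with $c=\pm(j+2^{-i})$, for integers $|d|\le m$, $0\le j\le mU$, and $1\le i\le m$. A move {\em has type} $(d,c)$ if its gain is at least $d$ and its cost is at most $c$.
\end{definition}

A sequence of types is {\em safe\/} if no nonempty subsequence has a sum $(d,c)$ with $d\ge0$ and $c\le0$.

\begin{lemma}\label{lem:safe}
If $R_1,\dots,R_t$ are disjoint and each $R_i$ has a move of type $x_i$, then $x_1,\dots,x_t$ is safe.
\end{lemma}
\begin{proof}
Otherwise apply the moves of an offending subsequence to $C$, one at a time. Inner edges for one set are outer for all the others. When we reach the move in $R_i$, the current cut therefore lies between the sets $C^-$ and $C^+$ of $R_i$. By supermodularity, $\kappa$ increases by at least the gain. We thus end with a $k$-way cut.

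The moves are disjoint, so their smallest indices are distinct. Hence their total cost is nonzero and has the same sign as the total change in $w^*$. This sign is negative, contradicting the choice of $C$.
\end{proof}

A {\em rule\/} declares, for each type $x$, exactly one of $x$ and $-x$ to be {\em forbidden}. A move is forbidden if it has a forbidden type.

\begin{lemma}\label{lem:rule}
To every sequence $\Lambda$ of types we can assign a rule, computable in $2^{O(\ell^2+|\Lambda|)}$ time, such that the following holds for some $r=O(\ell^2)$. If a sequence is safe, and each term is forbidden by the rule of the sequence of its predecessors, then it has at most $r$ terms.
\end{lemma}
\begin{proof}
Let $Y$ be a set of types with positive second coordinates. Say that $\Lambda$ {\em shatters\/} $Y$ if, for every choice of signs, appending the signed members of $Y$ to $\Lambda$ gives a safe sequence. If $2^{|Y|}>2m|Y|+1$, then two subsets of $Y$ have the same sum of first coordinates. Their difference or its negative is unsafe. So shattered sets have size $O(\ell)$, and their number $\Phi(\Lambda)$ is $2^{O(\ell^2)}$. We compute it exhaustively.

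Let $x$ have a positive second coordinate. A set $Y$ shattered by $(\Lambda,x)$ or by $(\Lambda,-x)$ is shattered by $\Lambda$. It does not contain $x$, since $x,-x$ is unsafe. If both shatter $Y$, then $\Lambda$ also shatters $Y\cup\{x\}$. Therefore
\[\Phi(\Lambda,x)+\Phi(\Lambda,-x)\le\Phi(\Lambda).\]
The rule of $\Lambda$ forbids the sign with the smaller value, breaking ties arbitrarily. Appending a forbidden type at least halves $\Phi$. A safe sequence shatters the empty set, so it has $\Phi\ge1$.
\end{proof}

\subsection{Curves and frames}
Color the vertex cells white and the face cells black. Color a rectangle black if its edge is cut, and white otherwise. Direct each edge of $\Theta$ so that it has a vertex cell on its right or a face cell on its left, and call it an {\em arc}. An arc between different colors then has black on its left. Since $\Theta$ is cubic, these arcs form node-disjoint directed cycles, which we call the {\em curves}. By Euler's formula, applied to each component of $G-C$, the number of curves is
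\begin{equation}\label{eq:euler}
2\kappa(C)+|E\setminus C|-|V|.
\end{equation}
The same holds with any other edge set in place of $C$.

An arc with a rectangle on its left {\em asserts\/} that the edge is cut. An arc with a rectangle on its right asserts that the edge is uncut. A directed path or cycle in $\Theta$ is {\em true\/} if all its assertions hold, that is, if it is contained in a curve. Paths and cycles are always simple, and a path may be a single node.

The algorithm maintains a growing set of {\em known\/} edges, whose status it has determined. A path or cycle is {\em live\/} if it asserts that some unknown edge is cut and that some unknown edge is uncut. A {\em contact\/} is an edge of $\Gamma$ that has an end on a live curve, but is not itself on a live curve. The algorithm does not know which edges are contacts. As the curves are disjoint, no new contacts arise when more edges become known.

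For a sufficiently large constant $c_0$, we fix
\begin{equation}\label{eq:h}
h=c_0r^2\ell^2=O(\ell^6).
\end{equation}

\begin{definition}
A {\em frame} is a nonempty subgraph $W$ of $\Gamma$ with at most $h$ components and at most $h$ faces. Each face carries the rule of some sequence of at most $r$ types. The frame is {\em valid} if, for each face, the set of nodes strictly inside it has at most $m/2$ inner edges, and has no move forbidden by the rule of that face.
\end{definition}

A spanning tree of $\Gamma$ is a valid frame with $O(m)$ contacts. Our aim is a valid frame with at most $h$ contacts.

\subsection{Listing the curves inside a frame}\label{sec:list}
This subsection proves the following lemma, which is the core of the algorithm.

\begin{lemma}\label{lem:list}
Given a valid frame $W$, with $2^{O(h\ell)}$ time and recursive calls, we can extend the set of known edges and compute a list $\LL$ of size $2^{O(h\ell)}$ such that
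\begin{itemize}
\item[(i)] every true path disjoint from $W$ is in $\LL$;
\item[(ii)] every live curve disjoint from $W$ has a component of $W$ on each of its two sides.
\end{itemize}
\end{lemma}

Sort the nodes outside $W$ by decreasing distance from $W$ in $\Gamma$, and let $N_j$ consist of the first $j$ of them. During stage $j$, the list $\LL$ consists of directed paths and cycles within $N_j$ that agree with the known statuses. It is closed under taking subpaths, and it contains all true paths and cycles within $N_j$.

The stage begins by listing every directed path or cycle within $N_j$ that agrees with the known statuses and leaves at most two old members when the new node is deleted. This roughly squares the size of the list, so we have to prune it.

Puncture the sphere at one node of each component of $W$. We prune as long as
\begin{itemize}
\item[(a)] $\LL$ has two live paths with the same first and last nodes that are homotopic in the punctured sphere, or
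\item[(b)] $\LL$ has a cycle with a side that contains an unknown rectangle but no puncture.
\end{itemize}
The paths between two nodes fall into $2^{O(h\ell)}$ homotopy classes; this standard fact is proved in Appendix~\ref{app}. A member path that is not live is determined by its first node, its length, and the one status it asserts for unknown edges. A cycle is a path plus an arc. So when (a) fails, $|\LL|=2^{O(h\ell)}$. A live curve has unknown rectangles on both sides, so when (b) fails in the last stage, we have (ii).

It remains to show that in case (a) or (b) we can {\em make progress}. This means that we find the status of an unknown edge, or find a member of $\LL$ that is not true. We then delete all members that contradict the status or contain the false member.

\paragraph{Pockets.}
We work in the universal cover of the punctured sphere, which is a plane. Nodes, arcs, cells, colors, and curves are lifted to it. A directed path or cycle in the cover is {\em listed\/} if its image in $\Theta$ is a member of $\LL$. A {\em bigon\/} is a pair of distinct listed paths from a node $x$ to a node $y$ with no other common node. A {\em pocket\/} is a closed disc in the cover that contains an unknown rectangle and is bounded by a bigon or a listed cycle.

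For a disc $D$ bounded in this way, $\alpha$ denotes the part of the boundary with $D$ on its right, and $\alpha'$ the part with $D$ on its left. For a bigon these are its two paths. For a cycle, one of them is the cycle and the other is empty. The empty part counts as true.

Every node of $D$ projects into $N_j$. Indeed, any other node has a path to a puncture avoiding $N_j$, and the lift of this path would leave every compact set without meeting the boundary of $D$. It follows that $D$ projects into a single face of $W$, and that every true path or cycle in $D$ is listed. The projection need not be injective on $D$.

\begin{lemma}\label{lem:interface}
Let $D$ be bounded by a bigon from $x$ to $y$. Color its rectangles in any way such that all cells of $D$ along $\alpha$ are white and all those along $\alpha'$ are black. Then some directed path $\beta$ from $y$ to $x$ runs through the interior of $D$ between black and white cells. A directed path that contains $\alpha$, and whose assertions agree with this coloring, is contained in the cycle $\alpha\beta$. The same holds for $\alpha'$ and $\alpha'\beta$.
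\end{lemma}
\begin{proof}
The boundary of the black part of $D$ consists of disjoint directed cycles. It contains $\alpha'$ and no arc of $\alpha$, so it contains a cycle $\alpha'\beta$ as described. The only arc leaving $y$ is the first arc of $\beta$, and the only arc entering $x$ is the last. At an internal node of $\beta$ all three cells are in $D$, so the coloring forces a path to continue along $\beta$, forwards and backwards.
\end{proof}

If the disc of a bigon is not a pocket, the known statuses give such a coloring. All cells to the right of $\alpha\beta$, and all cells to the left of $\alpha'\beta$, lie in $D$. We conclude:
\begin{itemize}
\item[$(*)$] If the disc $D$ of a bigon is not a pocket, then every listed path containing $\alpha$ or $\alpha'$ lies in $D$ and is not live.
\end{itemize}
Two distinct listed paths with the same first and last nodes contain a bigon: follow one of them from where they first diverge until it next meets the other. In case (a), we lift the two paths so that they have the same ends, and by $(*)$ this bigon bounds a pocket. In case (b), the side without punctures lifts to a pocket. Inside the pocket found, we choose an inclusion-minimal pocket $D$.

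\paragraph{Comparing two scenarios.}
Let $E_D$ be the set of edges of $G$ with a lifted rectangle in $D$, and let $Q\neq\emptyset$ be the unknown ones among them. The next lemma is where the rule is used.

\begin{lemma}\label{lem:select}
Let $S\subseteq Q$, and consider the statements
\[\text{\rm(A)}\quad \alpha\text{ is true and }C\cap Q\subseteq S,\qquad\qquad
\text{\rm(B)}\quad \alpha'\text{ is true and }S\subseteq C\cap Q,\]
where one specified inclusion is required to be strict. With $m^{O(1)}$ recursive calls we can name one of the two statements that is false.
\end{lemma}
\begin{proof}
Let $A$ be the edges that $\alpha$ asserts to be cut, and $B$ the edges that $\alpha'$ asserts to be uncut. We may assume $A\cap Q\subseteq S\subseteq Q\setminus B$, since otherwise (A) or (B) is visibly false. Call $X$ {\em admissible\/} if $A\cap Q\subseteq X\subseteq Q\setminus B$. Under either statement, $C\cap Q$ is admissible. Let $K$ be the known uncut edges of $E_D$, and define
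\[f(X)=\text{the number of components of }\bigl(V,\ B\cup K\cup(Q\setminus X)\bigr).\]
Let $R$ be the nodes strictly inside the face of $W$ into which $D$ projects. The edges of $E_D$ are inner for $R$, and no edge of $A\cup B$ is outer. For admissible $I\subsetneq Y$ we claim:
\begin{enumerate}
\item If $\alpha'$ is true and $C\cap Q=Y$, then restoring $Y\setminus I$ has gain at least $f(I)-f(Y)$.
\item If $\alpha$ is true and $C\cap Q=I$, then cutting $Y\setminus I$ has gain at least $f(Y)-f(I)$.
\end{enumerate}
The first claim follows from supermodularity, since $C^+$ is disjoint from $B\cup K\cup(Q\setminus Y)$.

For the second, let $O=E\setminus(E_D\cup A)$. Every edge outside $C^-$ belongs to $O\cup B\cup K\cup(Q\setminus I)$. By supermodularity, it suffices to show that adding $O$ to the graph defining $f(X)$ changes its number of components by an amount independent of $X$. The cells to the right of $\alpha'$ are vertex cells and rectangles, and consecutive ones are equal or adjacent. These vertices, together with the edges $B$ and their ends, thus form a connected or empty subgraph $G_B$.

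Suppose that a vertex $v$ is incident with both $E_D$ and $O$. Take a lift of its cell adjacent to a rectangle in $D$. If this lift were in $D$, then an arc of $\alpha$ would separate it from a rectangle of an edge of $O$, and this edge would be in $A$. So the lift is outside $D$, to the right of an arc of $\alpha'$, and $v\in G_B$. After contracting $G_B$, the sets $E_D$ and $O$ therefore share at most one vertex. This proves the second claim.

Now let $I$ range over the admissible subsets of $S$ and $Y$ over the admissible supersets, excluding $S$ itself on the strict side. For each value $a$ of $f(I)$, find the $w^*$-cheapest such set $I_a$ with $f(I_a)\ge a$. For each value $b$ of $f(Y)$, find the cheapest such set $Y_b$ with $f(Y_b)\ge b$. These are instances of our problem on minors of $G$ with at most $|Q|\le m/2$ edges. Strictness is enforced by trying each edge as the one in which the set differs from $S$. Form the matrix of types
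\[x_{ab}=\bigl(b-a,\ \hat w(Y_b\setminus I_a)\bigr).\]
If (A) holds, let $I=C\cap Q$ and $a=f(I)$. Then $w^*(I)\ge w^*(I_a)$, so for every $b$, cutting $Y_b\setminus I$ is a move of type $x_{ab}$. As the frame is valid, row $a$ has no forbidden entry. If (B) holds, let $Y=C\cap Q$ and $b=f(Y)$. For every $a$, restoring $Y\setminus I_a$ is a move of type $-x_{ab}$. So all entries of column $b$ are forbidden.

The matrix cannot have both a row and a column of these kinds, and we can check which is missing.
\end{proof}

\paragraph{A pocket bounded by a cycle.}
Choose $e\in Q$. Suppose first that the cycle is $\alpha'$. If it is true, then $Q\subseteq C$. Otherwise the white component of an unknown rectangle in $D$ would have a true cycle as its outer boundary, giving a smaller pocket. Apply Lemma~\ref{lem:select} with $S=Q\setminus\{e\}$ and (B) strict. If (A) is false, then $e$ is cut. If (B) is false, then $\alpha'$ is not true.

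If the cycle is $\alpha$, its truth implies $C\cap Q=\emptyset$ in the same way. We take $S=\{e\}$ with (A) strict, and learn that $\alpha$ is not true or that $e$ is uncut. In all cases we make progress.

\paragraph{A pocket bounded by a bigon.}
Here other pieces of curves may enter $D$, and we must control how far they reach. A {\em black cap\/} is a disc in $D$, to the left of its boundary, whose boundary consists of a subpath of $\alpha'$ from $a$ to $b\ne a$ and a listed path $\eta$ from $b$ to $a$ with no other node on $\alpha'$. A {\em white cap\/} is a disc in $D$, to the right of its boundary, whose boundary consists of a subpath of $\alpha$ from $a'$ to $b'\neq a'$ and a listed path $\eta'$ from $b'$ to $a'$ with no other node on $\alpha$. The caps depend only on $\LL$, not on $C$.

\begin{lemma}\label{lem:caps}
{\rm(i)} If $\alpha$ is true, then every unknown black rectangle in $D$ lies in a black cap. If $\alpha'$ is true, then every unknown white rectangle in $D$ lies in a white cap.

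{\rm(ii)} No unknown rectangle lies in both a black cap and a white cap.
\end{lemma}
\begin{proof}
For (i), let $\alpha$ be true, and take the component of the black part of $D$ containing the rectangle. Its outer boundary is a directed cycle of true arcs and arcs of $\alpha'$. It uses an arc of $\alpha'$, since otherwise it bounds a smaller pocket. Let $a$ and $b$ be its first and last nodes in the order of $\alpha'$. By planarity it visits its nodes on $\alpha'$ in that order, and then returns from $b$ to $a$ along a true path $\eta$. This path defines a black cap containing the component. The white case is symmetric.

For (ii), suppose that an unknown rectangle $\rho$ lies in two such caps. The boundary of their intersection contains no arc of $\alpha'$, for such an arc would be on the boundary of the white cap with the cap on its left. Likewise it contains no arc of $\alpha$. So $\eta\cup\eta'$ contains a cycle around $\rho$. In particular, $\eta\cap\eta'$ has $t\ge2$ components. Call them $s_1,\dots,s_t$ in the order of $\eta$.

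Suppose that two of them appear in the same order on $\eta'$. Then $\eta$ and $\eta'$ contain a bigon. Its disc is properly contained in $D$, as $\eta$ has no arc on the boundary of $D$, so it is not a pocket. By $(*)$ this disc contains all of $\eta\cup\eta'$, and hence $\rho$, a contradiction.

So $\eta'$ meets them in the order $s_t,\dots,s_1$. Following $\eta$ to $s_1$ and then $\eta'$, we get a path from $b$ to $a'$. Following $\eta'$ to $s_t$ and then $\eta$, we get a disjoint path from $b'$ to $a$. This is impossible, since $a,b,b',a'$ lie in this cyclic order on the boundary of $D$.
\end{proof}

Let $S$ consist of the edges of $Q$ all of whose rectangles in $D$ lie in black caps. By Lemma~\ref{lem:caps}, if $\alpha$ is true then $C\cap Q\subseteq S$, and if $\alpha'$ is true then $S\subseteq C\cap Q$.

We need one of these implications to give a strict inclusion. Color $D$ as it would be if $C\cap Q=S$. If a cell along $\alpha$ is black, the first inclusion is strict. If a cell along $\alpha'$ is white, the second is. Otherwise the path $\beta$ of Lemma~\ref{lem:interface} splits $D$ into two discs, and one of them contains an unknown rectangle. Say it is the one bounded by $\alpha\beta$; the other case is symmetric. If $\alpha$ were true and $C\cap Q=S$, then $\alpha\beta$ would be true and would bound a smaller pocket. So the first inclusion is strict.

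Lemma~\ref{lem:select} now names one of $\alpha$ and $\alpha'$ that is not true, and again we make progress.

\paragraph{The cost of pruning.}
Homotopy of paths, and hence equality of nodes in the cover, is tested by reducing words in a free group. Consider the pocket obtained from (a) or (b). The number of lifts of a triangle in it is zero next to a puncture, and differs by at most one between adjacent triangles. So the pocket has $O(m^2)$ triangles, and we can build it by a graph search. A listed path in it is given by its first node, its length, and a member of $\LL$. All smaller pockets and all caps can therefore be enumerated in $(m|\LL|)^{O(1)}$ time. Each stage starts with $2^{O(h\ell)}$ members, so it makes progress $2^{O(h\ell)}$ times. This completes the proof of Lemma~\ref{lem:list}.

\subsection{Halving the number of contacts}
Suppose that we have applied Lemma~\ref{lem:list} to a valid frame $W$. Call a live curve {\em free\/} if it is disjoint from $W$. The free curves divide the sphere into {\em zones}, which are adjacent in a tree-like fashion. Each zone is bounded by at most $h$ free curves, since beyond each of them lies a different component of $W$. Fix a rooted spanning forest $W_0$ of $W$, and a shortest path forest $T$ leading from all other nodes of $\Gamma$ to $W$.

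\begin{lemma}\label{lem:halve}
If $W$ has $M$ contacts, then we can list $2^{O(h^2\ell)}$ frames, one of which is valid and has at most $(M+h)/2$ contacts.
\end{lemma}
\begin{proof}
We construct the new frame with knowledge of $C$, and then show that it has a short description.

{\em A forest.} Let $q=\lfloor M/h\rfloor+1$. Number each contact in $W_0$ by the number of contacts above it. Some residue class modulo $q$ holds fewer than $h$ contacts, and we delete these. This leaves at most $2h$ rooted trees, with fewer than $q$ contacts on any path to a root.

We extend them to a rooted spanning forest $F$ of $\Gamma$. On each free curve, one node becomes a root. Every other node outside $W$ that is on a live curve takes its successor on the curve as its parent. The remaining nodes outside $W$ take their parents from $T$. A {\em root path}, from a node to its root, consists of a path in $T$, a member of $\LL$ followed by at most one arc, and a path in $W_0$; each part may be empty. The first part has at most one contact and the second has none. So a root path has at most $q$ contacts.

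{\em Its dual.} Let $H$ be the planar dual of $\Gamma$ without the edges dual to $F$. It is connected and has maximum degree three. A free curve has exactly one edge outside $F$, so the dual of that edge is a bridge of $H$. Deleting these bridges leaves one component for each zone. Every face of such a component contains a tree of $F$ that meets the closed zone. There are at most $3h$ such trees, namely those rooted in $W$ or on the curves bounding the zone.

A subcubic plane graph with $O(h)$ faces reduces to $O(h)$ nodes when we delete leaves and suppress nodes of degree two. By the planar separator theorem \cite{LT79}, $H$ has tree-width $O(\sqrt h)$. Path-width exceeds tree-width by at most a logarithmic factor, and for bounded degree, cut-width exceeds path-width by at most a constant factor \cite{Bod98}. Hence the triangles of $\Gamma$ can be ordered so that $O(\ell\sqrt h)$ edges of $H$ leave any prefix.

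{\em Intervals.} For an interval $J$ of this order, let $R(J)$ be the nodes all of whose triangles are in $J$. We scan the order, starting with an empty sequence $\Lambda$. From the current position, take the longest interval $J$ such that $R(J)$ has at most $m/2$ inner edges and no move forbidden by the rule of $\Lambda$. Give $J$ this rule. If a next triangle exists, it becomes an interval of its own, which has no inner edges and can have any rule. Let $J^+$ be $J$ with this triangle. If $R(J^+)$ has a forbidden move, append a forbidden type of it to $\Lambda$. Then continue after $J^+$.

The sets $R(J^+)$ are disjoint. By Lemmas~\ref{lem:safe} and~\ref{lem:rule}, we append at most $r$ types. At most one of the sets has more than $m/2$ inner edges. So there are $O(r)$ intervals, and there are at least two. The number $b\geq1$ of edges of $H$ between different intervals is $O(r\ell\sqrt h)$. By (\ref{eq:h}), we have $b\le h/8$.

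{\em The frame.} Let $W'$ consist of the corresponding $b$ edges of $\Gamma$ and the root paths of their ends. It has at most $b$ components and at most $b+1$ faces. Its number of contacts is at most
\[b+2bq\le 3b+2bM/h\le(M+h)/2.\]
The edges of $\Gamma$ between triangles of different intervals form a subgraph with no node of degree one. From any edge of $F$ in this subgraph, we can therefore descend in $F$ to an end of one of the $b$ edges. So the whole subgraph is contained in $W'$, and each face of $W'$ lies within one interval $J$. We give it the rule of $J$. The nodes inside the face belong to $R(J)$, and by supermodularity, a move in a subset of $R(J)$ is a move in $R(J)$ with at least the same gain. Thus $W'$ is valid.

The frame is specified by $O(h)$ nodes, edges, and members of $\LL$, and by $O(hr)$ types. This gives $2^{O(h^2\ell)}$ possibilities.
\end{proof}

\subsection{A frame with few contacts}
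\begin{lemma}\label{lem:finish}
Given a valid frame $W$ with at most $h$ contacts, with $2^{O(h^2\ell)}$ time and recursive calls, we can compute a list of edge sets that contains $C$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:list}, and define $W_0$ and the zones as above. Each component of the intersection of $W_0$ with the live curves is a path. It is either a whole tree of $W_0$, or incident with a contact in $W_0$. So there are at most $3h$ such paths, each determined by its ends. Between two consecutive ones, a curve follows a single arc, or a member of $\LL$ with an arc at each end. We can therefore guess all live curves that meet $W$.

Choose a {\em central\/} zone such that at most $m/2$ rectangles lie beyond each of its bounding curves. We also guess these at most $h$ curves, each of which is a path from $\LL$ plus an arc. All statuses asserted by the guessed curves now become known.

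Delete the sides of the unknown rectangles from the curves. What remains are whole curves and paths, and these depend only on the known statuses. Call the paths {\em strands}. The unknown rectangles and the strands form connected pieces, which partition the unknown edges into {\em classes}. For any cut that agrees with the known statuses, each of its curves visits at most one class. By (\ref{eq:euler}), on such cuts $\kappa$ is a constant plus a sum of one function for each class. Up to a constant, the function of a class counts components in the minor of $G$ obtained by deleting the known cut edges and contracting all other edges outside the class. For each class with at most $m/2$ edges, we recursively find the cheapest way of gaining each number of components.

There may be one class with more than $m/2$ edges. Its rectangles and strands avoid the guessed curves, so they lie in the central zone. We claim that all its edges have the same status. Otherwise some strand joins a black rectangle and a white one, and the curve through this strand is still live. It has not been guessed, so it is free. It runs along a rectangle in the central zone, so it bounds that zone. But then it has been guessed, a contradiction.

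We guess the common status, and combine the tables of the other classes by a knapsack computation. This gives the cheapest $k$-way cut agreeing with all our guesses, which is $C$.
\end{proof}

\subsection{Analysis and implementation}
Graphs of constant size are solved exhaustively. Otherwise we start with no known edges and with a spanning tree of $\Gamma$ as the frame. In each round we apply Lemma~\ref{lem:list}, and guess the next frame by Lemma~\ref{lem:halve}. The excess of the number of contacts over $h$ is at least halved in each round. After $O(\ell)$ rounds we can finish with Lemma~\ref{lem:finish}.

We reject a frame if one of its faces has more than $m/2$ inner edges. Apart from this, the time bounds do not depend on the guesses being right, for every pruning step deletes a member or declares an edge known. There are $2^{O(h^2\ell^2)}=2^{O(\ell^{14})}$ branches. The running time therefore satisfies
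\[\mathrm{Time}(m)\le2^{O(\ell^{14})}\bigl(1+\mathrm{Time}(m/2)\bigr),\]
and the recursion has depth at most $\ell$. We have proved

\begin{theorem}\label{thm:main}
For every $k$, a minimum $k$-way cut of a planar graph with $m$ edges and weights in $\{1,\dots,U\}$ can be found deterministically in $2^{O(\log^{15}(mU))}$ time.
\end{theorem}

\section{Planar graphs with arbitrary weights}
The weights entered above only through the number of types. We now give a simple algorithm that handles arbitrary positive weights, at the price of an exponential dependence on $k$. Again $G$ is connected. We need one known result.

\begin{lemma}[Thorup \cite{Tho08}]\label{lem:thorup}
In polynomial time one can compute a family of spanning trees of a connected weighted graph such that each minimum $k$-way cut has at most $2k-2$ edges in one of the trees.
\end{lemma}

We guess such a tree $T$ and thicken $G$ as before. Walk once around the thickened tree, and place a point for each end of each edge of $G$. For a non-tree edge, the point is where its rectangle is attached. For a tree edge, it is the corner where the walk leaves the vertex along that edge. This gives points $x_1,\dots,x_{2m}$.

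We define a graph $G'$ on these points. The two points of an edge $e$ are joined through its rectangle with weight $w(e)$. The points of a vertex are joined in order, inside its disc, by a path of infinite weight edges. Finally, $x_i$ and $x_{i+1}$ are joined along the walk by a {\em step\/} of weight zero. The graph $G'$ is planar and has maximum degree five.

Consider colorings of the points that use all of $k$ colors. The {\em cost\/} is the weight of the bichromatic edges. A coloring of finite cost gives a $k$-way cut of the same weight. A minimum $k$-way cut gives a coloring with at most $4k$ bichromatic steps, since the walk follows each tree edge twice. So it suffices to find a cheapest coloring with at most $4k$ bichromatic steps.

\paragraph{Merging intervals.}
Start with the partition $P_0$ of the points into singletons. If $P_i$ consists of $p\ge2$ intervals, then contracting them gives a planar graph, which has at most $3(p-1)$ adjacent pairs. So some two consecutive intervals have at most $12$ neighbors in total. We merge them to get $P_{i+1}$. No other interval gains neighbors, so in every $P_i$, every interval has at most $12$ neighbors.

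\begin{theorem}\label{thm:fpt}
A minimum $k$-way cut of a planar graph with arbitrary positive weights can be found deterministically in $k^{O(k)}n^{O(1)}$ time.
\end{theorem}
\begin{proof}
A {\em state\/} at level $i$ consists of a connected set $X$ of at most $4k$ intervals of $P_i$, a color for each neighboring interval, a set of required colors, and a budget $b\le4k$. We consider the colorings of the points in $X$ that use all required colors and make at most $b$ steps with an end in $X$ bichromatic. The value of the state is the least cost of the edges with an end in $X$. By the degree bound, each level has $k^{O(k)}m$ states.

Level $0$ is solved exhaustively. At level $i>0$, the set $X$ consists of at most $4k+1$ intervals of $P_{i-1}$. In a feasible coloring, at most $4k$ of them are not monochromatic. We guess these, and the colors of the others. The uncolored intervals form connected sets that are pairwise non-adjacent and have only colored neighbors. We distribute the remaining budget and required colors among them. The cost is then a sum of values from level $i-1$ and of the costs of edges with both ends colored. There are $k^{O(k)}$ choices in all, and we take the best. The answer is read from the single interval of the last level.
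\end{proof}

\section{No polynomial time algorithm}
We reduce from Grid Tiling, which is W[1]-hard in $t$ \cite[Section 14.4.1]{CFK15}. We use it in the following form. There is a $t\times t$ array of variables with domain $[N]=\{1,\dots,N\}$, and each two adjacent variables have a set of allowed pairs of values. The question is whether all these constraints can be satisfied.

We pass through a problem on dense subgraphs. An instance of {\em exact density\/} is a planar graph $H$ with positive integer sizes $s(v)$, and two integers $\sigma,a\ge0$. It asks for a vertex set $X$ with $s(X)=\sigma$ that spans $e(X)\ge a$ edges.

\begin{lemma}\label{lem:density}
From a Grid Tiling instance we can compute polynomially many instances of exact density, with all numbers bounded by $2^{O(t^2)}N^{O(1)}$, such that it is satisfiable if and only if one of them has a solution.
\end{lemma}
\begin{proof}
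We build a planar digraph from gadgets, each with special vertices called {\em options}.

A variable gadget is an $N\times N$ grid with all edges directed away from the diagonal. Its options are the vertices $(i,i)$. Each side of the grid is a directed path, and option $(i,i)$ reaches a final segment of it with $i$ or $N+1-i$ vertices, depending on the side. So this length determines $i$. Around the grid, the sides are alternately clockwise and counterclockwise. We place the gadgets as in the array and mirror every other one, in a checkerboard pattern. Facing sides then point the same way.

Between two facing sides we place a constraint gadget. This is an $N\times N$ grid with all edges directed towards $(1,1)$, placed so that its two sides ending at $(1,1)$ face the two variables. Vertex $(i,j)$ reaches final segments of lengths $i$ and $j$ on these sides. For each allowed pair of values, we add a pendant option with an arc to the vertex $(i,j)$ given by the lengths that represent these values.

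Finally, between a side of a variable gadget and the side of the constraint gadget facing it, we add $N$ {\em links}. The $i$th link has an arc from the $i$th last vertex of both sides. The digraph is planar.

Let $\gamma(v)=2$ for a link. For an option, let $-\gamma(v)$ be the total length of its segments on linked sides. All other vertices have $\gamma(v)=0$. A set $X$ is {\em closed\/} if no arc leaves it. Suppose that $X$ is closed and has one option from each gadget. Two linked sides with segment lengths $l$ and $l'$ contribute at least $2\max\{l,l'\}-l-l'=|l-l'|$ to $\gamma(X)$. Equality holds if $X$ has only the vertices reachable from its options. So the instance is satisfiable if and only if such an $X$ exists with $\gamma(X)=0$.

Number the gadgets $0,\dots,g-1$, where $g=O(t^2)$, and give the options of gadget $j$ the value $2^j$. A sum of $g$ powers of two equals $2^g-1$ only if they are distinct. So $X$ has one option from each gadget exactly when it has $g$ options of total value $2^g-1$. We try all values for $|X|$ and for the sum $a$ of the out-degrees in $X$. Given this sum, $X$ is closed if and only if $e(X)\ge a$.

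Apart from $e(X)\ge a$, we have imposed five linear equations on $X$. We merge them into one equation $s(X)=\sigma$ by treating them as digits in a sufficiently large base of size $2^{O(t^2)}N^{O(1)}$. Taking $|X|$ as the leading digit makes all sizes positive.
\end{proof}

\paragraph{Blocks.}
For $p\ge5$, the {\em block\/} $B_p$ has vertices $(i,j)$ with $i\in\mathbb Z_p$ and $0\le j<p$. We join $(i,j)$ to $(i,j+1)$ and to $(i+1,j+1)$, and add a cycle through each of the rows $j=0$ and $j=p-1$. The block is simple, planar, and $4$-regular, and row $0$ bounds a face. It has two families of $p$ paths, on which $i$ and $i-j$, respectively, are constant. These paths are edge-disjoint, and two from different families meet exactly once.

Let $\delta(S)$ be the number of block edges leaving a set $S$. If $\delta(S)<p$, then each family has a path with no such edge, and all these paths lie on the same side. We call $S$ {\em large\/} if they lie in $S$, and {\em small\/} otherwise. A small set meets at most $\delta(S)$ paths in total. So it has at most $\delta(S)^2/4$ vertices, of which at most $\delta(S)/2$ are in row $0$. Since $\delta$ is even and the block has no $K_4$, it follows that a nonempty proper subset has $\delta(S)\ge6$, unless it or its complement is a single vertex.

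\begin{theorem}\label{thm:hard}
Unless {\rm FPT} $=$ {\rm W[1]}, there is no polynomial time algorithm for minimum $k$-way cut in simple unweighted planar graphs of maximum degree five.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:density}, it suffices to show that such an algorithm solves exact density in time polynomial in the graph and the numbers. Let $H$ have $n_0$ vertices and $m_0$ edges. Put $\mu=2n_0+1$ and $\Delta=6(\mu m_0+2n_0)$. Choose a polynomially bounded $P>\Delta$ such that $P^2/4$ exceeds both $2n_0\Delta^2$ and $3P\,s(V(H))$.

Replace each vertex $v$ by a block with $p_v=\lceil P\sqrt{s(v)}\rceil$. Replace each edge by $\mu$ edges between the rows $0$ of the two blocks, so that all these edges form a matching and the resulting graph $G$ is planar. Let $n$ be its number of vertices. For every $X$, the sum $\sum_{v\in X}p_v^2$ is within $P^2/4$ of $P^2s(X)$. We claim that a solution exists if and only if, for some $k$ with $|n-k-P^2\sigma|\le P^2/4$, there is a $k$-way cut of size at most $2k+\mu(m_0-a)$.

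Given a solution $X$, we isolate all vertices outside the blocks of $X$, and let $k$ be their number. This cuts $2k+\mu(m_0-e(X))$ edges.

Conversely, take such a cut, with $z$ edges and $\kappa\ge k$ components. It splits the individual blocks into $\pi\ge\kappa$ connected {\em pieces}. Summing over the pieces,
\[\sum_S\bigl(\delta(S)/2-2\bigr)\le z-2\pi\le\mu m_0-2(\pi-k).\]
A whole block contributes $-2$, and all other terms are non-negative. Hence $\pi-k\le\Delta$, and the pieces with $\delta(S)\ge6$ have $\sum\delta(S)\le\Delta$. In particular, every piece is large or small.

Let $X$ be the vertices of $H$ whose block has a large piece. Such a block has at most $\Delta^2/4$ vertices outside this piece. In any other block, all but $\Delta^2/4$ vertices are singleton pieces. So $k$ is within $2n_0\Delta^2$ of $\sum_{v\notin X}p_v^2$. It follows that $|P^2s(X)-P^2\sigma|<P^2$, that is, $s(X)=\sigma$.

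At most $\mu e(X)$ uncut matching edges join two large pieces. Consider a component after the cut. Let $j$ be the number of its matching edges with an end in a small piece, and let $y$ be the sum of $\delta(S)/2$ over its pieces. A small piece has at most $\delta(S)/2$ ends of matching edges, so $y\ge j$. If the component has no large piece, then $y\ge j+2$. For $j\ge2$ this follows from $y\ge2j$, and for $j\le1$ it holds because there are $j+1$ pieces, each contributing at least $2$. At most $n_0$ components have a large piece. Summing over the components and adding the cut matching edges, we get
\[z\ge2\kappa-2n_0+\mu(m_0-e(X)).\]
Thus $\mu(a-e(X))\le2n_0<\mu$, and $e(X)\ge a$.
\end{proof}

\appendix
\section{Counting homotopy classes}\label{app}
We prove the bound used in Section~\ref{sec:list}: if at most $h$ nodes of $\Gamma$ are punctured, then the simple paths from $u$ to $v$ avoiding the punctures fall into $2^{O(h\ell)}$ homotopy classes. The argument is the usual encoding by normal coordinates.

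Mark the punctures together with $u$ and $v$. Let $p$ be the number of marked nodes, so $p\le h+2$ and $p=O(m)$. Walking around a spanning tree of $\Gamma$, we draw a simple closed curve that passes through all marked nodes and crosses each edge at most twice. The marked nodes divide it into $p$ open segments, and it divides the sphere into two discs. A simple path from $u$ to $v$ is cut into $O(m)$ non-crossing chords of these discs.

If a chord has both ends on the same segment, we push an innermost such chord across the segment. This passes over no marked node, keeps the path simple, and removes two crossings. We repeat this while possible.

Now regard $u$ and $v$ as two more segments. For each disc and each pair of segments, record the number of chords joining them. Since the chords do not cross, these numbers determine the order of the chord ends along each segment, and hence the homotopy class. The pairs with a nonzero number form an outerplanar graph in each disc, so there are $O(p)$ of them. Each number is $O(m)$. The number of possible records is therefore $m^{O(p)}=2^{O(h\ell)}$.

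\end{document}
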